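# Invariant random maps and invariant subalgebras for groups without normal FC-subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a countable group all of whose normal subgroups are icc. We prove that every invariant random map of Γ is supported on Fourier multipliers. In particular, if Γ has trivial amenable radical, then every invariant von Neumann subalgebra of L(Γ) comes from a normal subgroup, as predicted by Chifan, Das and Sun. For groups without nontrivial normal subgroups of exponent 2, our condition is also necessary.

## 1. Introduction

Let Γ be a countable group, and let $L(\Gamma)$ be its von Neumann algebra, with unitaries $\lambda_g$ and trace $\tau$. We consider three rigidity properties for the conjugation action of Γ.

- Γ has the **ISR property** [AJ] if every invariant von Neumann subalgebra of $L(\Gamma)$ is $L(N)$ for a normal subgroup $N$.
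- Γ is **IRA rigid** [AGHJ] if every invariant probability measure on the space of von Neumann subalgebras is the image of an invariant random subgroup under $\Delta\mapsto L(\Delta)$.
- An *invariant random map* (IRM) is an invariant probability measure on the space of normal trace-preserving unital completely positive maps $T:L(\Gamma)\to L(\Gamma)$. Γ is **IRM rigid** [AGHJ] if every IRM is supported on Fourier multipliers, that is, on maps with $T(\lambda_g)\in\mathbb C\lambda_g$ for all $g$.

If the conditional expectation onto $M$ is a Fourier multiplier, then $M=L(\{g:\lambda_g\in M\})$. Hence IRM rigidity implies IRA rigidity, which implies ISR [AGHJ, §1].

### Previous results

Amrutam, Glasner, Hartman and Jiang [AGHJ, Theorems 1.1, 1.3, 1.5] proved IRM rigidity for finite products of acylindrically hyperbolic groups with trivial amenable radical, and for finite products of mixed identity-free groups. For general split adjoint $S$-arithmetic groups of higher rank they obtained only IRA rigidity.

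The ISR property is known, among other cases, for:

- centre-free higher rank lattices as in Kalantar–Panagopoulos [KP];
- icc acylindrically hyperbolic groups [AJ, CDS];
- the finitary symmetric group [JZ] and full groups of simple Bratteli diagrams [DJ];
- groups with trivial amenable radical whose regular character is non-factorizable [DJ];
- Thompson's group $F$ [AD] and mixed identity-free groups [AKP].

Chifan, Das and Sun [CDS, §1] predicted that every group with trivial amenable radical has ISR. Amrutam, Hartman and Oppelmayer [AHO] settled the case of amenable subalgebras. The general problem is recorded as open in [JX].

### New results

A group is *icc* if its nontrivial conjugacy classes are infinite, and *FC* if all its conjugacy classes are finite. Call a group **normally icc** if all its normal subgroups are icc. The elements with finite conjugacy class form a characteristic subgroup, so this is equivalent to having no nontrivial normal FC-subgroup.

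**Theorem A.** *Every countable normally icc group is IRM rigid. More generally, let Γ be countable and let $R$ be a normal subgroup such that $\Gamma/R$ is normally icc. Then for every IRM of Γ, almost every $T$ satisfies*
$$T(\lambda_g)\in L(R)\lambda_g\qquad\text{for all }g\in\Gamma .$$

FC-groups are amenable. So the second statement applies to every countable group, with $R$ its amenable radical.

**Corollary B.** *The following countable groups are IRM rigid, hence IRA rigid and ISR:*

1. *all groups with trivial amenable radical;*
2. *all Zariski dense subgroups of connected adjoint semisimple algebraic groups, over any field;*
3. *all infinite simple groups, and all just infinite groups that are not virtually abelian;*
4. *all mixed identity-free groups;*
5. *all groups obtained from these by extensions and countable direct sums.*

Item 1 proves the prediction of [CDS]. The corollary contains the three theorems of [AGHJ] quoted above. Item 2 upgrades their arithmetic theorem from IRAs to IRMs, with no assumption of splitting or higher rank.

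Theorem A is sharp apart from one exception at the prime 2.

**Theorem C.** *Let Γ be a countable group with no nontrivial normal subgroup of exponent 2. The following are equivalent: Γ is normally icc; Γ is IRM rigid; Γ is IRA rigid; Γ has ISR. If Γ is torsion-free, these hold if and only if Γ has no nontrivial abelian normal subgroup.*

The hypothesis cannot be dropped: [ADJS, Theorem A] gives an infinite ISR group with a nontrivial normal subgroup of exponent 2.

We also obtain a relative statement of the kind studied in [A, AD, AKP].

**Corollary D.** *Let $N$ be a normal subgroup of a countable group Γ. Suppose that $N$ is normally icc and $C_\Gamma(N)=1$. Then every $N$-invariant random map on $L(\Gamma)$ is supported on Fourier multipliers. In particular, every $N$-invariant von Neumann subalgebra of $L(\Gamma)$ is $L(\Delta)$ for a subgroup Δ.*

We do not extend the theorem of [AGHJ] on individual boomerang subalgebras. As shown there, it already fails for some mixed identity-free groups.

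### Method

As in [AGHJ], we encode maps by positive definite functions on $\Gamma\times\Gamma$. Bessel's inequality is used in [DJ, A, AGHJ] to prove that such functions vanish. We use it instead to force commutation relations (Section 3). Deducing structure from unavoidable commutation goes back to B. H. Neumann [N].

An extremal argument for weak limits then produces actions in which a conjugacy class has bounded displacement, up to any given scale (Section 5). In an ultrapower, a lemma of Trofimov [T] (Section 4) turns this into a contradiction (Section 6).

**Conventions.** We write ${}^ta=tat^{-1}$ and $[a,b]=aba^{-1}b^{-1}$. Permutation actions are on the right. For an ultrafilter $p$, "for $p$-most $x$" means "for all $x$ in some member of $p$". A function is *$p$-constant* if it is constant on a member of $p$. A function that is not $p$-constant avoids any given finite set for $p$-most $x$.

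## 2. Reduction to positive definite functions

Let Γ be any group, acting on $X=\Gamma\times\Gamma$ by ${}^t(g,h)=({}^tg,{}^th)$. Call $\psi:X\to\mathbb C$ **admissible** if it is positive definite, invariant under this action, and satisfies $\psi(g,1)=\psi(1,g)=\delta_{g,1}$. Put
$$\kappa(g,h)=hg^{-1}.$$

**Theorem 2.1.** *Let ψ be admissible and let $\Gamma/R$ be normally icc. If $\psi(x)\ne0$, then $\kappa(x)\in R$.*

Sections 3–6 prove this theorem. We first deduce the results of the introduction.

*Proof of Theorem A.* Put $\psi_T(g,h)=\tau(T(\lambda_g)\lambda_h^*)$. It is positive definite by complete positivity, since
$$\sum_{i,j}\bar c_ic_j\psi_T(g_i^{-1}g_j,h_i^{-1}h_j)=\tau\Big(\sum_{i,j}\bar c_ic_j\lambda_{h_i}T(\lambda_{g_i}^*\lambda_{g_j})\lambda_{h_j}^*\Big)\ge0.$$
Its two marginals are $\delta_1$, because $T$ is unital and trace-preserving. So for an IRM μ, the function $\psi=\int|\psi_T|^2\,d\mu(T)$ is admissible. By Theorem 2.1 and countability, for almost every $T$ and all $g$, the Fourier support of $T(\lambda_g)$ lies in $Rg$. ∎

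*Proof of Corollary B.* We show that a normal FC-subgroup $F$ of any listed group is trivial.

1. $F$ is amenable.
2. The Zariski closure of $F$ is a product of simple factors, so it is connected and centre-free. Each element of $F$ centralizes a finite-index subgroup of $F$, which is dense in this closure. So the element is trivial.
3. Otherwise the normal closure of a nontrivial element of $F$ would be a finitely generated FC-subgroup of finite index. Then Γ would be virtually abelian, which an infinite simple group is not either.
4. If $1\neq a\in F$ has $m$ conjugates in $F$, then $[a,[t,a]^{m!}]=1$ is a nontrivial mixed identity in $t$.
5. The absence of nontrivial normal FC-subgroups passes to extensions and direct sums. ∎

*Proof of Theorem C.* It remains to show that a nontrivial normal FC-subgroup $F$ obstructs ISR. Both constructions are known; see [AJ, Example 3.5] and [CDS, DJ].

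If $g\in F$ is not central in $F$, the centre of $L(F)$ contains the sum of the $F$-conjugates of $\lambda_g$, but not $\lambda_g$. If $F$ is abelian, choose $g\in F$ with $g^2\ne1$. The subalgebra of $L(F)$ fixed by inversion contains $\lambda_g+\lambda_g^{-1}$, but not $\lambda_g$. In either case we have an invariant subalgebra not of the form $L(\Delta)$.

The last assertion holds because torsion-free FC-groups are abelian. ∎

We will use the following observation twice.

**(2.1)** *If $d$ normalizes an icc subgroup $Q$ and has finitely many $Q$-conjugates, then $d$ centralizes $Q$.*

Indeed, $d$ centralizes a finite-index normal subgroup $Q_0$ of $Q$. For $w\in Q$, the element $[w,d]\in Q$ also centralizes $Q_0$, so it is trivial.

*Proof of Corollary D.* Define ψ as in the proof of Theorem A. It is now only $N$-invariant. Its restriction to $N\times N$ is admissible, so this restriction vanishes off the diagonal.

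Suppose $\kappa(x)\neq1$. By (2.1), there are $N$-conjugates $x_1,x_2,\dots$ of $x$ with the $\kappa(x_i)$ distinct. For $i\ne j$, the element $x_j^{-1}x_i$ lies in $N\times N$ and is off the diagonal. So the $x_i$ give orthonormal vectors in the GNS space of ψ. Each has inner product $\psi(x)$ with the cyclic vector, whence $\psi(x)=0$. ∎

## 3. Forced commutation

In this section Γ is any group, ψ is admissible, and $R$ is any normal subgroup. Write $t\mapsto\bar t$ for the quotient map onto $G=\Gamma/R$. Call $d\in G$ **good** if $d=\bar\kappa(x)$ for some $x$ with $\psi(x)\neq0$. Conjugates of good elements are good.

The GNS construction gives unit vectors $v(x)$, $x\in X$, spanning a Hilbert space, with
$$\langle v(x),v(y)\rangle=\psi(y^{-1}x).$$
Put $\xi=v(1,1)$. By invariance of ψ, the formulas
$$\sigma(t)v(x)=v({}^tx),\qquad U(b,c)\,v(g,h)=v(gc^{-1},bhc^{-1})$$
define unitary representations of Γ and of $\Gamma\times\Gamma$. They have the following properties.

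- $\sigma(t)U(b,c)\sigma(t)^{-1}=U({}^tb,{}^tc)$.
- $U(b,c)v(x)=v(x')$ for a point $x'$ with $\kappa(x')=b\,\kappa(x)$.
- For $x=(g,h)$, the unitary $U_x=U(\kappa(x),g^{-1})$ satisfies $U_x\xi=v(x)$.

For fixed $g$, the vectors $v(g,h)$ are orthonormal, and likewise for fixed $h$. Hence
$$\psi(g,\cdot)\in\ell^2(\Gamma),\qquad\psi(\cdot,h)\in\ell^2(\Gamma).\tag{3.1}$$

For an ultrafilter $p$ on $X$, let $\eta_p$ be the weak limit of $v(x)$ along $p$, and put
$$\Lambda_p=\{b\in G:\ x\mapsto\bar\kappa(x)^{-1}\,b\,\bar\kappa(x)\text{ is $p$-constant}\}.$$
This is a subgroup of $G$. For $t\in\Gamma$ we have $\eta_{{}^tp}=\sigma(t)\eta_p$ and $\Lambda_{{}^tp}={}^{\bar t}\Lambda_p$.

**Lemma 3.1.** *For $\varepsilon>0$, the set $\{\bar\kappa(y):|\langle\eta_p,v(y)\rangle|\ge\varepsilon\}$ meets at most $\varepsilon^{-4}$ right cosets of $\Lambda_p$.*

*Proof.* Take finitely many $y_i=(g_i,h_i)$ with $|\langle\eta_p,v(y_i)\rangle|\geq\varepsilon$. Put $k_i=\kappa(y_i)$, and assume $\bar k_j\bar k_i^{-1}\notin\Lambda_p$ for $i\neq j$. Let $x=(g,h)$ be a variable tending to $p$. Write $i\sim j$ if the Γ-valued function $h^{-1}k_jk_i^{-1}h$ is $p$-constant. This is an equivalence relation.

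*There are at most $\varepsilon^{-2}$ classes.* Put
$$z_i={}^{g_i}(y_i^{-1}x)=(gg_i^{-1},\,k_i^{-1}hg_i^{-1}).$$
Then $\lim_p|\langle v(z_i),\xi\rangle|\geq\varepsilon$, and
$$\langle v(z_i),v(z_j)\rangle=\psi\big(g_jg_i^{-1},\ g_j\,(h^{-1}k_jk_i^{-1}h)\,g_i^{-1}\big).$$
If $i\not\sim j$, this tends to $0$ by (3.1). Bessel's inequality for asymptotically orthonormal vectors gives the bound.

*Each class has at most $\varepsilon^{-2}$ elements.* Fix a class and an index $0$ in it. For $i$ in the class, let $\zeta_i$ be the $p$-constant value of $h^{-1}k_0k_i^{-1}h$. For $p$-most $x$ we have $z_i=(gg_i^{-1},k_0^{-1}h\zeta_ig_i^{-1})$. Conjugating by $\zeta_ig_i^{-1}$ and inverting gives
$$z_i'=(\zeta_ig^{-1}g_i\zeta_i^{-1},\ h^{-1}k_0g_i\zeta_i^{-1}).$$
Again $\lim_p|\langle v(z_i'),\xi\rangle|\ge\varepsilon$, and
$$\langle v(z_i'),v(z_j')\rangle=\psi\big(\zeta_jg_j^{-1}\,(g\zeta_j^{-1}\zeta_ig^{-1})\,g_i\zeta_i^{-1},\ \ \zeta_jg_j^{-1}g_i\zeta_i^{-1}\big).$$
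The second coordinate is constant. In the first, $g\zeta_j^{-1}\zeta_ig^{-1}=\kappa(x)^{-1}k_jk_i^{-1}\kappa(x)$ for $p$-most $x$, and this is not $p$-constant when $i\ne j$. So (3.1) and Bessel's inequality apply again. ∎

Call $p$ **good** if it contains the Γ-orbit of a point $x_0$ with $\psi(x_0)\ne0$. In that case $\langle\eta_p,\xi\rangle=\psi(x_0)$, so $\eta_p\neq0$.

**Lemma 3.2.**

(a) *For every $p$ and $\varepsilon>0$, the set*
$$S_p(\varepsilon)=\{\bar b:\ |\langle U(b,c)\eta_p,\eta_p\rangle|>\varepsilon\text{ for some }c\}$$
*meets at most $\varepsilon^{-4}$ right cosets of $\Lambda_p$.*

(b) *If $p$ is good, then a single right coset of $\Lambda_p$ contains $\bar\kappa(x)$ for $p$-most $x$.*

(c) *If $d_1,d_2,\dots$ are conjugates of one good element, then there are $i<j<l<m$ with*
$$d_l^{-1}(d_jd_i^{-1})d_l=d_m^{-1}(d_jd_i^{-1})d_m .$$

(d) *If a good element normalizes an icc subgroup $Q\le G$ without centralizing it, then $Q$ contains a nontrivial good element.*

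*Proof.* (a) Given finitely many such pairs $(b_i,c_i)$, choose $y$ with $|\langle U(b_i,c_i)v(y),\eta_p\rangle|>\varepsilon$ for all $i$. Apply Lemma 3.1 to the elements $\bar b_i\bar\kappa(y)$.

(b) We have $\lim_{y\to p}\langle\eta_p,v(y)\rangle=\|\eta_p\|^2>0$. By Lemma 3.1, finitely many cosets contain $\bar\kappa(y)$ for $p$-most $y$. As $p$ is an ultrafilter, one coset does.

(c) Write $d_m=\bar\kappa(x_m)$, with all $x_m$ in one orbit on which $\psi\ne0$. Let $p$ be the image of a nonprincipal ultrafilter on $\mathbb N$ under $m\mapsto x_m$. By (b), $d_jd_i^{-1}\in\Lambda_p$ for some $i<j$. Then $d_m^{-1}(d_jd_i^{-1})d_m$ takes one value for infinitely many $m$.

(d) Let the element be $d=\bar\kappa(x)$, with $\psi(x)\neq0$. By (2.1), there are conjugates $x_1,x_2,\dots$ of $x$ such that the $d_i=\bar\kappa(x_i)$ are distinct $Q$-conjugates of $d$. Since $\langle v(x_i),\xi\rangle=\psi(x)$, the vectors $v(x_i)$ are not pairwise orthogonal. So $\langle U_{x_j}^{-1}v(x_i),\xi\rangle\neq0$ for some $i\ne j$. This shows that $d_j^{-1}d_i\in Q\setminus\{1\}$ is good. ∎

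The next lemma says that conjugation along a good ultrafilter cannot push a normal subgroup into a subgroup that does not contain it.

**Lemma 3.3.** *Let $p$ be good, let $B\trianglelefteq G$, and let $\Lambda\le G$ with $B\not\subseteq\Lambda$. Then there is $b\in B$ such that ${}^{\bar\kappa(x)}b\notin\Lambda$ for $p$-most $x$.*

*Proof.* Write $d=\bar\kappa(x)$, and say "most $d$" for "$p$-most $x$". Suppose the conclusion fails. Then for each $b\in B$ we have ${}^db\in\Lambda$ for most $d$.

For $a\in\Lambda_p$, let $\alpha(a)$ be the $p$-constant value of $d^{-1}ad$. Since $ad=d\alpha(a)$ for most $d$, we get
$${}^{ad}b\in\Lambda\ \text{ for most }d\qquad(a\in\Lambda_p,\ b\in B).\tag{3.2}$$
By Lemma 3.2(b), most $d$ lie in a set $T$ of conjugates of one good element, with $TT^{-1}\subseteq\Lambda_p$. Fix $\beta\in B\setminus\Lambda$.

We construct $d_m\in T$ and $\beta_m\in B$ such that, with $f_m={}^{\beta_m}d_m$:

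1. ${}^{d_md_i^{-1}}\beta\in\Lambda$ for $i<m$;
2. $f_m^{-1}(f_jf_i^{-1})f_m\neq f_l^{-1}(f_jf_i^{-1})f_l$ for $i<j<l<m$.

Condition 2 contradicts Lemma 3.2(c).

Suppose the terms before $m$ have been chosen. For $i<j<m$ write
$$f_jf_i^{-1}=\gamma_{ij}a_{ij},\qquad a_{ij}=d_jd_i^{-1}\in\Lambda_p,\quad\gamma_{ij}\in B.$$
Choose $d'\in T$ with $d'^{-1}a_{ij}d'=\alpha(a_{ij})$ for all $i<j<m$. For most $d''\in T$, the element $u=d''d'^{-1}\in\Lambda_p$ commutes with every $a_{ij}$ and satisfies ${}^u\gamma_{ij}\in\Lambda$. Fix such a $u$, and put $\beta_m=u^{-1}\beta u$.

We claim that most $d$ can serve as $d_m$. This is clear for condition 1. Suppose that condition 2 fails for most $d$, for some $i<j<l$. Put $a=a_{ij}$, $\gamma=\gamma_{ij}$ and $z=f_l^{-1}\gamma af_l$. Then for most $d$,
$$\beta_m^{-1}\gamma a\beta_m={}^d(\beta_m^{-1}z\beta_m).$$
Multiply on the right by $a^{-1}={}^d\alpha(a)^{-1}$ to get
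$$\beta_m^{-1}\cdot\gamma\cdot{}^a\beta_m={}^db,\qquad\text{where } b=\beta_m^{-1}z\beta_m\alpha(a)^{-1}.$$
The element $b$ does not depend on $d$, and it lies in $B$ because the left side does. Conjugating by $u$, which commutes with $a$, gives
$$\beta^{-1}\cdot{}^u\gamma\cdot{}^a\beta={}^{ud}b .$$
Here ${}^u\gamma\in\Lambda$ by the choice of $u$, and ${}^a\beta\in\Lambda$ by condition 1. The right side lies in Λ for most $d$, by (3.2). So $\beta\in\Lambda$, a contradiction. ∎

## 4. Bounded displacement

The next lemma is a uniform form of Trofimov's theorem on bounded automorphisms of graphs [T]. We give a proof based on Dicman's collecting argument.

**Lemma 4.1.** *For every $n$ there is $f(n)$ with the following property. Let $M$ be a group generated by a symmetric conjugation-invariant set $S$. If $M$ acts on a set and $|\omega S|\le n$ for a point ω, then $|\omega[M,M]|\le f(n)$.*

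*Proof.* We first show that $\omega[M,M]$ is finite. We may assume that the action is transitive. Since $\omega mS=\omega Sm$, we have $|\omega'S^j|\le n^j$ for every point $\omega'$.

Let $P$ be the set of elements all of whose cycles are finite. An element fixing $\omega'$ permutes each finite set $\omega'S^j$. So an element with one finite cycle belongs to $P$.

*Claim. If $T\subseteq P$ is symmetric and conjugation-invariant, and $\omega T$ is finite, then $\omega\langle T\rangle$ is finite.*

Write $\omega T=\{\omega s_1,\dots,\omega s_k\}$ with $s_i\in T$, and let $\omega'\in\omega T^m$. Among all expressions
$$\omega'=\omega\,t_1\cdots t_l\,s_1^{a_1}\cdots s_k^{a_k},\qquad t_j\in T,\quad a_i\ge0,\quad l+\textstyle\sum a_i=m,$$
choose one with $(a_k,\dots,a_1)$ lexicographically maximal. Suppose $l>0$. We can replace $t_1$ by some $s_i$, and move it to the right until it joins $s_i^{a_i}$, conjugating the letters it passes. Those letters stay in $T$. This increases $a_i$ and keeps $a_{i+1},\dots,a_k$, contradicting maximality. So $l=0$, and $\omega\langle T\rangle$ lies in the finite set $\omega\langle s_1\rangle\cdots\langle s_k\rangle$. This proves the claim.

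Applying the claim to finite unions of conjugacy classes shows that $P$ is a normal subgroup. It contains the stabilizer of ω, so $S$ has finite image in $M/P$. Hence the centre of $M/P$ has finite index, and its derived subgroup is finite by Schur's theorem. As $M/P$ is torsion-free, it is abelian.

So the claim applies to $T=\{[s,s']:s,s'\in S\}$, which generates $[M,M]$. Thus $\omega[M,M]$ is finite.

Suppose there were examples $(M_i,S_i,\omega_i)$, for one $n$, with $|\omega_i[M_i,M_i]|\to\infty$. Let $T_i$ be the corresponding sets of commutators. Then $|\omega_iT_i^j|\geq\min(j,|\omega_i[M_i,M_i]|)$. In a nonprincipal ultraproduct we get $|\omega S|\le n$ and $|\omega T^j|\geq j$ for all $j$. This contradicts the finiteness just proved, applied to $\langle S\rangle$. ∎

## 5. Constructing actions with bounded displacement

From now on, suppose that Theorem 2.1 fails. Thus $G=\Gamma/R$ is normally icc, and there is $x_0$ with
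$$\theta:=|\psi(x_0)|>0,\qquad\bar\kappa(x_0)\ne1 .$$
Let $X_0$ be the union of the orbits of $x_0$ and $x_0^{-1}$. Let $Z$ be the compact space of ultrafilters on $X_0$. Each $p\in Z$ is good and has $|\langle\eta_p,\xi\rangle|=\theta$. The map $p\mapsto\eta_p$ is weakly continuous.

The set $D=\bar\kappa(X_0)$ is conjugation-invariant. It is symmetric, since $\kappa(x^{-1})$ is conjugate to $\kappa(x)^{-1}$. Let $N$ be the derived subgroup of $\langle D\rangle$. It is nontrivial, because $G$ has no nontrivial abelian normal subgroup. Moreover,
$$\{d^{-1}bd:d\in D\}\ \text{ is infinite for every }b\in N\setminus\{1\}.\tag{5.1}$$
Otherwise Lemma 4.1, applied to the conjugation action of $\langle D\rangle$, would give $b$ a finite conjugacy class in the icc group $N$.

**Proposition 5.1.** *There is $n$ such that for every $r\geq1$ there are $b\in N\setminus\{1\}$ and a $G$-set Ω with the following properties. Let $C$ consist of $1$ and all conjugates of $b^{\pm1}$. Then $\langle C\rangle$ acts faithfully on Ω, and*
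$$\big|\{\omega\cdot{}^tb^{\pm1}:t\in C^r\}\big|\le n\qquad\text{for every }\omega\in\Omega.$$

*Proof.* Fix $r$, and let $\rho>0$ be small. The constants implied by $O(\rho)$ depend only on θ and $r$. We impose one smallness condition on ρ, in Step 5.

**Step 1: an extremal choice.** For $b\in G$, put $Z_b=\{p\in Z:b\notin\Lambda_p\}$. This set is closed, and
$$Z_{b^{-1}}=Z_b,\qquad Z_{bb'}\subseteq Z_b\cup Z_{b'},\qquad Z_{{}^{\bar t}b}={}^tZ_b .$$
By (5.1), $Z_b\ne\emptyset$ for $b\in N\setminus\{1\}$. Define
$$E(b)=\inf_{p\in Z_b}\|\eta_p\|^2,\qquad E_*=\sup_{b\in N\setminus\{1\}}E(b)\le1,$$
with $E(1)=\infty$. Put
$$B=\{b\in N:E(b)>E_*-\rho^2/2\},\qquad Y=\{p\in Z:\|\eta_p\|^2<E_*+\rho^2/2\},$$
and $Y_b=Y\cap Z_b$. Then $B$ is a nontrivial normal subgroup of $G$, the set $Y$ is Γ-invariant, and $Y_b\neq\emptyset$ for every $b\in B\setminus\{1\}$. For $b\in\Gamma$ we write $Z_b,Y_b$ for $Z_{\bar b},Y_{\bar b}$.

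This choice gives an approximate compactness property.

**(5.2)** *Let $b\in B$, let $(q_i)_{i\in I}$ be a family in $Y_b$, and let $\mathcal U$ be an ultrafilter on $I$. Then $\|\eta_{q_i}-\eta_{q_j}\|<2\rho$ for all $i,j$ in some member of $\mathcal U$.*

Indeed, $q=\lim_{\mathcal U}q_i$ lies in $Z_b$, and $\eta_{q_i}\to\eta_q$ weakly. Hence
$$\lim_{\mathcal U}\|\eta_{q_i}-\eta_q\|^2=\lim_{\mathcal U}\|\eta_{q_i}\|^2-\|\eta_q\|^2<\rho^2 .$$

Fix $a\in\Gamma$ with $\bar a\in B\setminus\{1\}$, and put $K=\{\eta_q:q\in Y_a\}$. By (5.2), $K$ has no infinite $2\rho$-separated subset. So it has a finite $2\rho$-net $K_0\subseteq K$. For $t\in\Gamma$ and a vector η, define
$$\ell_\eta(t)=\|\sigma(t)\eta-\eta\|,\qquad\ell(t)=\sup_{\eta\in K}\ell_\eta(t).$$
These functions of $t$ are symmetric and subadditive. Since $\sigma(a)K=K$, we also have $\ell({}^at)=\ell(t)$.

**Step 2: elements that almost fix $K$.** *Let $b\in\Gamma$ and $p\in Z_b$. There are $\delta\in\Gamma$ and a unitary of the form $W=U(\delta,c)$ such that*
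$$[b,\delta]\notin R,\qquad\ell(\delta)\le6\rho,\qquad|\langle W\eta,\eta\rangle|\geq|\langle\eta,\eta_p\rangle|^2-9\rho\quad(\eta\in K).\tag{5.3}$$

We take $\delta=\kappa(x)\kappa(x')^{-1}$ and $W=U_xU_{x'}^{-1}$. We check that each condition holds if we first choose $x'$, and then $x$, in suitable members of $p$.

The first condition says that $\bar\kappa(x)^{-1}\bar b\bar\kappa(x)\neq\bar\kappa(x')^{-1}\bar b\bar\kappa(x')$. For each $x'$ it holds for $p$-most $x$, because $\bar b\notin\Lambda_p$.

For the second, let $\eta=\eta_q\in K_0$, with $q\in Y_a$. Since $B\not\subseteq\Lambda_q$, Lemma 3.3 gives $b'\in B$ such that ${}^{\kappa(x)^{-1}}q\in Y_{b'}$ for $p$-most $x$. By (5.2), the vectors $\sigma(\kappa(x))^{-1}\eta$ are within $2\rho$ of each other for $x$ in a member of $p$. This gives $\ell_\eta(\delta)<2\rho$ for all $\eta\in K_0$, and so $\ell(\delta)\le6\rho$.

For the third, let $\eta\in K_0$, and let ζ be the weak limit of $U_x^{-1}\eta$ along $p$. Then
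$$\lim_{x'\to p}\lim_{x\to p}\langle W\eta,\eta\rangle=\|\zeta\|^2\geq|\langle\zeta,\xi\rangle|^2=|\langle\eta,\eta_p\rangle|^2 .$$
So we can achieve the third inequality on $K_0$ with error ρ. Passing to $K$ costs at most $8\rho$ more.

**Step 3: an iterated commutator of bounded depth.** Apply Step 2 to $a$ and any $p\in Z_a$, obtaining $\delta_0$. Put $b_0=[a,\delta_0]$. Then $\bar b_0\in B\setminus\{1\}$ and $\ell(b_0)\le\ell({}^a\delta_0)+\ell(\delta_0)\le12\rho$.

Suppose $b_j$ and $p_1,\dots,p_j$ have been defined, with $j\ge0$. If possible, choose $p_{j+1}\in Y_{b_j}$ such that
$$|\langle\eta_{p_{j+1}},\eta_{p_i}\rangle|\le\theta^2/2\qquad(1\le i\le j).$$
Apply Step 2 to $b_j$ and $p_{j+1}$, obtaining $\delta_{j+1}$ and $W_{j+1}$. Put $b_{j+1}=[b_j,\delta_{j+1}]$. If there is no such $p_{j+1}$, stop.

Multiply the vectors $\eta_{p_1},\dots,\eta_{p_j}$ by phases so that each has inner product θ with ξ. Estimating the squared norm of their sum gives $j^2\theta^2\le j+j^2\theta^2/2$. So the process stops at some $J$ with $1\le J\le2/\theta^2$.

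Put $b=b_J$, so that $\bar b\in B\setminus\{1\}$. This $\bar b$ is the element required by the proposition. By induction, $\ell(b_j)=O(\rho)$ for $0\le j\le J$.

**Step 4: estimates on $Y_b$.** Since $b_j=b_{j-1}\cdot{}^{\delta_j}b_{j-1}^{-1}$, with $b_{-1}=a$, we have
$$Y_{b_j}\subseteq Y_{b_{j-1}}\cup{}^{\delta_j}Y_{b_{j-1}} .$$
Hence for $q\in Y_b$, the vector $\eta_q$ lies within $6(J+1)\rho$ of $K$. Since the process stopped, we also have $|\langle\eta_q,\eta_{p_i}\rangle|>\theta^2/2$ for some $1\le i\le J$. Together with (5.3), this gives the following.

**(5.4)** *Suppose that $\|\eta\|\le1$ and that η is within $O(\rho)$ of $\eta_q$ for some $q\in Y_b$. Then $\ell_\eta(\delta_j)$ and $\ell_\eta(b_j)$ are $O(\rho)$ for $0\le j\le J$. Moreover, for some $1\le i\le J$,*
$$|\langle W_i\eta,\eta\rangle|\geq\theta^4/4-O(\rho).$$

**Step 5: counting.** Let
$$\Omega=\bigsqcup_{q\in Y}\Lambda_q\backslash G .$$
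The group $B$ acts faithfully, since $Y_{b'}\ne\emptyset$ for all $b'\in B\setminus\{1\}$. Let Γ act through $G$, and regard $C$ as the subset of Γ consisting of $1$ and the conjugates of $b^{\pm1}$.

Fix $\omega\in\Omega$. Its stabilizer in $G$ is $\Lambda_q$ for some $q\in Y$. Put $\eta=\eta_q$.

Suppose that $s={}^\gamma b^{\pm1}$ moves ω. Then $q'={}^{\gamma^{-1}}q$ lies in $Y_b$, so $\ell_\eta(s)=\ell_{\eta_{q'}}(b)=O(\rho)$ by (5.4). If instead $s\in C$ moves $\omega u$, we apply this to ${}^us$ and obtain
$$\ell_\eta(us)\le\ell_\eta(u)+O(\rho),\qquad\ell_\eta(s)\le2\ell_\eta(u)+O(\rho).$$

Let $\mathcal B=\omega C^{2r+1}$. Use the first inequality along a shortest path from ω. It shows that each point of $\mathcal B$ is $\omega u$ with $\ell_\eta(u)=O(\rho)$. By the second inequality, each $s\in C$ either fixes $\mathcal B$ pointwise or has $\ell_\eta(s)=O(\rho)$.

If $b$ fixes $\mathcal B$ pointwise, the set to be counted is $\{\omega\}$. Otherwise $b$ moves some $\omega u$ with $\ell_\eta(u)=O(\rho)$. Then ${}^{u^{-1}}q\in Y_b$, so (5.4) applies to η. Fix the index $i$ that it provides.

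Let $t=s_1\cdots s_r\in C^r$. Obtain $t'$ by deleting the letters that fix $\mathcal B$ pointwise. The path from ω that spells $tb^{\pm1}t^{-1}$ stays in $\mathcal B$. Therefore
$$\omega\cdot{}^tb^{\pm1}=\omega\cdot{}^{t'}b^{\pm1},\qquad\ell_\eta(t')=O(\rho).$$
Now expand $b_i={}^{b_{i-1}}\delta_i\cdot\delta_i^{-1}$, and $b_j=b_{j-1}\cdot{}^{\delta_j}b_{j-1}^{-1}$ for $j>i$. This gives
$${}^{t'}b^{\pm1}=e_1\cdots e_m,\qquad m=2^{J-i+1},\qquad e_l={}^{u_l}\delta_i^{\pm1},$$
where each $u_l$ is $t'$ times a word of length at most $J$ in $b_{i-1},\delta_{i+1},\dots,\delta_J$. By (5.4), there is a constant $A=A(\theta,r)$ such that all the $u_l$ and all partial products $e_1\cdots e_l$ lie in
$$P=\{u\in\Gamma:\ell_\eta(u)\le A\rho\}.$$

For $w\in P^2$, (5.4) gives
$$|\langle\sigma(w)W_i^{\pm1}\sigma(w)^{-1}\eta,\eta\rangle|\geq\theta^4/4-O(\rho).$$
We take ρ so small, in terms of θ and $r$, that the right side exceeds $\theta^4/8$. Then the image of ${}^w\delta_i^{\pm1}$ in $G$ lies in $S_q(\theta^4/8)$.

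Put $\Sigma=\{{}^u\delta_i^{\pm1}:u\in P\}$ and $n_0=\lceil(8/\theta^4)^4\rceil$. By Lemma 3.2(a),
$$|\omega u\Sigma|=|\omega\cdot{}^u\Sigma|\le n_0\qquad(u\in P).$$
By induction on $l$, the point $\omega e_1\cdots e_l$ takes at most $n_0^l$ values as $t$ and the sign vary. So the proposition holds with
$$n=n_0^{\,2^{\lceil2/\theta^2\rceil}},$$
which does not depend on $r$. ∎

## 6. Proof of Theorem 2.1

For each $r$, take $b_r$ and $\Omega_r$ from Proposition 5.1. Fix a nonprincipal ultrafilter on the indices $r$, and denote ultrapowers by a star. Then $G^*=\Gamma^*/R^*$. The function $\psi^*((x_r))=\lim\psi(x_r)$ is admissible on $\Gamma^*\times\Gamma^*$. So Section 3 applies to it, and "good" now refers to $\psi^*$.

The group $G^*$ is normally icc. Indeed, a group fails to be normally icc exactly when, for some $m$, it has a set $\{a_1,\dots,a_m\}$ with $a_1\neq1$ that is normalized by every conjugate of $a_1$. For each $m$ this is a first-order sentence, so Łoś's theorem applies.

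Let $H\le N^*$ be the normal closure in $G^*$ of $b=(b_r)\neq1$. Let Ω be the ultraproduct of the $\Omega_r$. It is a $G^*$-set on which $H$ acts faithfully. Every element of $H$ is a finite product of conjugates of $b^{\pm1}$. So Proposition 5.1 gives
$$\big|\{\omega\cdot{}^ts^{\pm1}:t\in H\}\big|\le n\qquad(\omega\in\Omega)\tag{6.1}$$
for $s=b$, and hence for every $G^*$-conjugate $s$ of $b$.

The elements of $D^*$ are good, because $|\psi|=\theta$ on $X_0$. So (5.1) implies:

**(6.2)** *No nontrivial element of $H$ commutes with all good elements of $G^*$.*

Let $\mathcal V$ be the family of nontrivial normal subgroups of $H$ whose orbits on Ω have uniformly bounded size. It is invariant under conjugation by $G^*$.

**(i) $\mathcal V$ is nonempty.** The group $H$ is not abelian, so $b$ has two noncommuting conjugates $s,s'$. Let $M$ be their normal closure in $H$. By (6.1) and Lemma 4.1, the orbits of $[M,M]$ have size at most $f(2n)$. So $[M,M]\in\mathcal V$.

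**(ii) No member of $\mathcal V$ is abelian.** Otherwise choose an abelian $V\in\mathcal V$ whose largest orbit size $m\geq2$ is as small as possible. For $\gamma\in G^*$, the group $Q=[V,{}^\gamma V]$ is normal in $H$ and lies in $V\cap{}^\gamma V$.

Suppose that $Q\ne1$. By minimality, $Q$ has an orbit Δ of size $m$. Then Δ is also an orbit of $V$ and of ${}^\gamma V$. Transitive abelian permutation groups are regular, so all three groups induce the same abelian group on Δ. Hence $Q$ acts trivially on Δ, which is absurd.

So all conjugates of $V$ commute. They generate a nontrivial abelian normal subgroup of $G^*$, a contradiction.

**(iii) Some $V\in\mathcal V$ embeds in the product of its nonabelian finite simple quotients.** Choose $V\in\mathcal V$ to minimize the largest order of the permutation groups that it induces on its orbits.

Let $V_0$ be the intersection of the kernels of all finite simple quotients of $V$. It is characteristic in $V$. On each nontrivial $V$-orbit it induces a proper subgroup of the group induced by $V$. By minimality, $V_0=1$.

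The intersection of the kernels of the nonabelian finite simple quotients is therefore abelian. It is characteristic in $V$, so it is trivial by (ii).

Fix this $V$. Let $\pi_\iota:V\to F_\iota$, $\iota\in I$, be its nonabelian finite simple quotients, one for each kernel. Since the kernels are distinct, $V$ maps onto $\prod_{\iota\in I_0}F_\iota$ for every finite $I_0\subseteq I$. For $a\in V$, put $\operatorname{supp}a=\{\iota:\pi_\iota(a)\neq1\}$.

**(iv) Every nontrivial element of $V$ has infinite support.** Suppose that some nontrivial element has finite support $I_0$. The elements supported in $I_0$ then form a nontrivial normal subgroup of $\prod_{\iota\in I_0}F_\iota$, which contains a factor. So $V$ has a normal subgroup $F$ that is finite, simple and nonabelian.

The $H$-conjugates of $F$ are normal in $V$. They generate their direct sum, which is an FC-group and a minimal normal subgroup of $H$. Any two $G^*$-conjugates of this direct sum coincide or commute. So together they generate a nontrivial normal FC-subgroup of $G^*$, a contradiction.

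By surjectivity onto finite subproducts, (iv) implies that $V$ is icc.

**(v) $V$ contains a nontrivial good element.** Let $H_1$ be the subgroup generated by the good elements that lie in $H$. Both $H_1$ and $Q=C_H(H_1)$ are normal in $G^*$, hence icc.

If $Q\neq1$, then (6.2) and Lemma 3.2(d) give a nontrivial good element in $Q$. This element lies in the centre of $H_1$, which is impossible. So $Q=1$.

Thus some good element of $H$ does not centralize $V$. It normalizes $V$, so Lemma 3.2(d) gives a good element $d\in V\setminus\{1\}$.

**(vi) The contradiction.** We choose $V$-conjugates $d_1,d_2,\dots$ of $d$ inductively so that:

- $d_m\ne d_l$ for $l<m$;
- $d_m^{-1}ad_m\neq d_l^{-1}ad_l$ whenever $a=d_jd_i^{-1}$ and $i<j<l<m$.

For $\iota\in\operatorname{supp}d$, let $\mathcal C_\iota$ be the conjugacy class of $\pi_\iota(d)$. It has at least two elements. The set $\mathcal C_\iota\mathcal C_\iota^{-1}$ generates $F_\iota$, by simplicity. So for $1\ne z\in F_\iota$, the expression $y^{-1}zy$ takes at least two values as $y$ ranges over $\mathcal C_\iota$.

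At stage $m$ there are finitely many requirements. One of the first kind can be met by prescribing $\pi_\iota(d_m)\in\mathcal C_\iota$ at any single $\iota\in\operatorname{supp}d$. One of the second kind can be met in the same way at any single $\iota\in\operatorname{supp}a$, noting that $a\ne1$ and $\operatorname{supp}a\subseteq\operatorname{supp}d$.

These supports are infinite by (iv), so we can use a different coordinate for each requirement. Since $V$ maps onto finite subproducts, some $V$-conjugate $d_m$ of $d$ has all the prescribed values.

The resulting sequence contradicts Lemma 3.2(c). This proves Theorem 2.1. ∎
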